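\documentclass[a4paper,11pt,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{lmodern,amsmath,amssymb,amsthm,mathrsfs,enumitem,microtype}
\usepackage[in]{fullpage}
\usepackage[colorlinks=true]{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{conj}[thm]{Conjecture}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{setup}[thm]{Setup}
\newtheorem{conv}[thm]{Notation and conventions}
\setlist[enumerate]{label={\upshape(\roman*)}}

\newcommand{\Z}{\mathbf{Z}}
\newcommand{\N}{\mathbf{N}}
\newcommand{\bP}{\mathbb{P}}
\newcommand{\bA}{\mathbb{A}}
\newcommand{\sF}{\mathscr{F}}
\newcommand{\sS}{\mathscr{S}}
\newcommand{\sO}{\mathscr{O}}
\newcommand{\sL}{\mathscr{L}}
\newcommand{\sE}{\mathscr{E}}
\newcommand{\fT}{\mathfrak{T}}
\newcommand{\fc}{\mathfrak{c}}
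\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fn}{\mathfrak{n}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\fq}{\mathfrak{q}}
\newcommand{\fj}{\mathfrak{j}}
\newcommand{\rh}{\mathrm{rh}}
\newcommand{\et}{\mathrm{\acute{e}t}}
\newcommand{\wt}{\widetilde}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Frac}{Frac}
\DeclareMathOperator{\GL}{GL}

\begin{document}

\title{The reduction from regular rings to valuation rings}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove a substitute for the principalization of ideals that holds on every regular Noetherian scheme, in all dimensions and characteristics. Every modification of such a scheme acquires a section after finitely many Zariski localizations and pullbacks of the blow-up of the plane at the origin, and this property characterizes regularity. More strongly, a finitary Zariski sheaf of spaces that injects along these pullbacks and is contractible on valuation rings is contractible on regular local rings. No prime is inverted, and no base field, excellence, or transfer along alterations is required. The proof adapts key polynomials to rings without a coefficient ring: we keep a polynomial structure only modulo monomials of positive size, and we control the precision lost at limit key polynomials. In the last section we deduce descent to the Riemann--Zariski space, and we show that reductive torsors over regular schemes can be glued from torsors over valuation rings.
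\end{abstract}

\maketitle
\tableofcontents

\section{Zariski's local uniformization and the reduction to valuation rings}

Zariski's approach to resolution of singularities \cite{Zar40} relates regular local rings and valuation rings in two directions. In one direction, every valuation ring should be a filtered colimit of regular local rings, so theorems about the latter should pass to the former. Guided by this, Guo \cite{Guo24} proved the Grothendieck--Serre conjecture over all valuation rings. In the other direction, one would like to pass from valuation rings back to regular rings. The expected mechanism is the following form of resolution.

\begin{conj}[Principalization]\label{conj}
Every modification of an excellent regular integral scheme is dominated by a finite sequence of blow-ups in regular centers.
\end{conj}

This is known in characteristic zero \cite{Hir64} and in dimension at most three \cite{CP08}. The usual replacement is Gabber's theorem on alterations of degree prime to $\ell$ \cite{IT14}. It applies to problems that have transfers, and it says nothing at the residue characteristic. The Grothendieck--Serre conjecture illustrates the situation. Liu \cite{Liu26} has settled it for unramified regular rings by the geometry of smooth schemes. For ramified rings, Tursunbaev \cite{Tur26} treats special orthogonal groups through alterations of odd degree, assuming that $2$ is invertible, and Guo \cite{Guo26} treats quasi-split groups in dimension two.

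We prove an unconditional local variant of Conjecture \ref{conj}, in which blow-ups in regular centers are replaced by the following morphisms.

\begin{defn}\label{pencil}
Let $s_1,s_2$ be sections of line bundles $\sL_1,\sL_2$ on a scheme $T$. Their \emph{pencil} $T'\to T$ is the zero locus of $s_1Z_2-s_2Z_1$ in the bundle of lines in $\sL_1\oplus\sL_2$. Locally, it is the pullback of the blow-up of $\bA^2$ at the origin along $(s_1,s_2)$. Among derived schemes we use the derived zero locus, so a pencil is a derived blow-up of codimension two in the sense of \cite{KST18,KR}. A \emph{pencil cover} of $T$ is a finite family obtained from $\{T\}$ by repeatedly replacing a member by a pencil over it or by a finite cover by quasi-compact opens.
\end{defn}

A \emph{chain ring} is a nonzero ring whose ideals are totally ordered, such as a nonzero quotient of a valuation ring.

\begin{thm}\label{geom}
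For a Noetherian integral scheme $X$, the following are equivalent:
\begin{enumerate}
\item $X$ is regular;
\item for every modification $\wt X\to X$, there is a pencil cover $\{T_i\to X\}$ all of whose members factor through $\wt X$;
\item for every modification $\wt X\to X$ and every chain ring $C$, the map $\wt X(C)\to X(C)$ is surjective.
\end{enumerate}
\end{thm}

Pencils make any finitely generated ideal locally principal on any scheme. However, they acquire extra components when $(s_1,s_2)$ is not a regular sequence, and the content of (ii) is that these components also map to $\wt X$.

For cohomological applications, one must control the overlaps of a cover as well. We say that a map of spaces $Y\to Y'$ \emph{reflects fillings} if, for all $k\geq0$, a map $\partial\Delta^k\to Y$ extends to $\Delta^k$ whenever its composite to $Y'$ does. For $k=0$ this says that $Y$ is nonempty if $Y'$ is. A map with a homotopy left inverse reflects fillings. Our main result is the following.

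\begin{thm}\label{main}
Let $\Lambda$ be a countable ring, for instance $\Z$, and let $\sF$ be a finitary Zariski sheaf of spaces on derived $\Lambda$-schemes. Assume that
\begin{enumerate}
\item $\sF(T)\to\sF(T')$ reflects fillings for every pencil $T'\to T$;
\item $\sF(V)$ is contractible for every valuation ring $V$ over $\Lambda$.
\end{enumerate}
Then $\sF(X)$ is contractible for every regular Noetherian $\Lambda$-scheme $X$ of finite dimension.
\end{thm}

Applying this to all shifts of a sheaf of spectra, we see that a finitary cohomology theory which injects along derived blow-ups and vanishes on valuation rings vanishes on regular schemes. Such injectivity holds, for example, for localizing invariants \cite{Kha20}. Valuation rings are known to detect finitary sheaves that have descent for all abstract blow-ups \cite{GL01,GK15}. That condition forces nilinvariance and fails for $K$-theory, coherent cohomology, and torsors. Theorem \ref{main} asks for injectivity along the pullbacks of a single blow-up.

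Here are two consequences.

\begin{cor}[Corollary \ref{RZ}]
Let $\sF$ be a finitary Zariski sheaf of spaces on derived schemes that sends pencils to equivalences. For a regular Noetherian integral scheme $X$ of finite dimension,
\[
\sF(X)\xrightarrow{\ \sim\ }\varinjlim\nolimits_{\wt X}\sF(\wt X),\qquad\text{where $\wt X$ ranges over the modifications of $X$.}
\]
\end{cor}

\begin{thm}[Theorem \ref{torsors} and Corollary \ref{GS}]
Let $G$ be a reductive group scheme over a regular Noetherian integral scheme $X$ with function field $K$. The groupoid of $G$-torsors over $X$ is unchanged by sheafification for the rh-topology, whose local rings are the valuation rings. Moreover,
\[
H^1_{\rh}(X,G)\cong\ker\bigl(H^1_{\et}(X,G)\to H^1_{\et}(K,G)\bigr).
\]
\end{thm}

The members of our covers are singular, and we do not prove Conjecture \ref{conj} or local uniformization. Nor do we settle the ramified case of the conjectures of Grothendieck--Serre and Nisnevich. The last theorem only restates the former as the vanishing of $H^1_{\rh}$ on regular local rings.

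We turn to the method. Valuations on a rational function field $E(y)$ are described by the key polynomials of MacLane and Vaqui\'e \cite{Mac36,Vaq07}, whose limit case goes back to Kaplansky \cite{Kap42}. Each key polynomial is used by making it comparable with the previous monomials, which is a toric operation. Related presentations of valuation rings by complete intersections appear in the work of Gabber--Ramero \cite[Chapter~6]{GR03} and Popescu \cite{Pop26a,Pop26b}, which is the closest to ours. These methods ascend through a tower of subfields. A ramified regular local ring has no corresponding tower of smooth fibrations.

We observe that such a tower is only needed \emph{to positive precision}. After one blow-up, a regular local ring becomes a polynomial ring modulo the exceptional parameter. A toric operation preserves such a congruence with no loss, because both sides are base changes along the same map of monoid algebras. (Comparing rings of different characteristics through their truncations is an idea of Krasner and Deligne \cite{Del84}.) A limit key polynomial does cost some precision, but as little as we wish (Proposition \ref{move}). Finally, a diagonal argument in the style of the Rasiowa--Sikorski lemma keeps the total loss below the available precision.

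Section \ref{s:toric} reduces the theorem to following one obstruction along closed points. Section \ref{s:charts} introduces polynomial structures of finite precision, and \S\ref{s:keys} carries out the step with key polynomials. The induction is completed in \S\ref{s:proof}, and \S\ref{s:appl} contains the applications.

\begin{conv}
Schemes and derived schemes are quasi-compact and quasi-separated. A \emph{modification} is a proper birational morphism of integral schemes. A presheaf is \emph{finitary} if it sends cofiltered limits with affine transition maps to filtered colimits, and we write $\sF(A)$ for $\sF(\Spec A)$. Monoids are commutative and multiplicative. A submonoid $M$ of a group $L$ is \emph{valuative} if $L=M\cup M^{-1}$. A monoid is \emph{ind-free} if each finite subset lies in a submonoid isomorphic to some $\N^i\times\Z^j$. Standard facts are collected in Appendix \ref{app}.
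\end{conv}

\section{Toric expansions and the localization of obstructions}\label{s:toric}

This section contains all the homotopy theory that we need. Its outcome is that an obstruction over a local ring survives at some closed point of a limit of toric modifications.

\begin{setup}\label{setup}
Until Theorem \ref{birational}, we fix a countable regular local ring $R$ with fraction field $K$. A \emph{model} is a separated derived $R$-scheme whose generic fiber is $\Spec K$ or empty. We fix a finitary Zariski sheaf of spaces $\sF$ on models such that
\begin{enumerate}
\item $\sF(T)\to\sF(T')$ reflects fillings for every pencil between models;
\item $\sF(V)$ is contractible for every valuation ring $V$ of $K$ containing $R$.
\end{enumerate}
A local ring $O$ with $R\subset O\subset K$ is \emph{good} if $\sF(O)$ is contractible, that is, if every map $\partial\Delta^k\to\sF(O)$ can be filled. We aim to show that $R$ is good.
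\end{setup}

\begin{defn}
An \emph{expansion} of such an $O$ is a cofiltered system of models $T_\alpha$, proper over $O$, with two properties. First, each $\sF(O)\to\sF(T_\alpha)$ reflects fillings. Second, for each point $t=(t_\alpha)$ of the spectral space $\fT=\varprojlim|T_\alpha|$, the ring $O_t=\varinjlim\sO_{T_\alpha,t_\alpha}$ is discrete and is an $R$-subalgebra of $K$.
\end{defn}

The generizations of $t$ form $\Spec O_t$, so $\dim\fT\leq\dim R$ by Lemma \ref{spectral}. By properness and compactness, each point of $\fT$ specializes into the closed fiber. Thus the closed points of $\fT$ lie over the closed point of $O$.

\begin{lemma}\label{localize}
Consider an expansion of $O$ such that $O_t$ is good for every nonclosed $t$. If a map $\sigma\colon\partial\Delta^k\to\sF(O)$ cannot be filled, then it cannot be filled in $\sF(O_t)$ for some closed point $t$.
\end{lemma}

\begin{proof}
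A quasi-compact open $U\subset\fT$ comes from opens $U_\alpha\subset T_\alpha$ for large $\alpha$. The rule $U\mapsto\varinjlim\sF(U_\alpha)$ defines a sheaf whose stalks are the $\sF(O_t)$. Let $\sS$ be the sheaf of fillings of $\sigma$ in it. Its stalks at nonclosed points are contractible. Assume that all its stalks are nonempty. It suffices to find a global section: this fills $\sigma$ over some $T_\alpha$, hence over $O$.

By quasi-compactness, we need only show that if $\sS$ has sections over quasi-compact opens $U_1$ and $U_2$, then it has one over $U_1\cup U_2$. Put $Z=U_2\setminus U_1$ and let $U$ range over the quasi-compact opens with $Z\subset U\subset U_2$. The intersection of the $U\cap U_1$ consists of proper generizations of points of $Z$, so it contains no closed point of $\fT$. By Lemma \ref{spectral}, $\varinjlim_U\sS(U\cap U_1)$ is contractible. The two sections are therefore homotopic over some $U\cap U_1$, and they glue over $U_1\cup U=U_1\cup U_2$.
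\end{proof}

\begin{lemma}\label{monomial-blowup}
Let $Q\cong\N^i\times\Z^j$, let $Q\to O\setminus\{0\}$ be a homomorphism, and let $W$ be the blow-up of a nonzero monomial ideal of $\Z[Q]$. The derived pullback $T$ of $W$ to $O$ is a model, and $\sF(O)\to\sF(T)$ reflects fillings.
\end{lemma}

\begin{proof}
The generic point of $O$ maps into the torus, so $T$ is a model. By Lemma \ref{goward}, $W$ is dominated by a sequence of pencils that are isomorphisms over the torus. Its pullback $T_1\to\Spec O$ is a sequence of pencils between models. The composite $\sF(O)\to\sF(T)\to\sF(T_1)$ reflects fillings, hence so does the first map.
\end{proof}

\begin{prop}\label{toric}
Let $L'$ be an abelian group with a homomorphism to $K^\times$, and let $P\subset L'$ be an ind-free submonoid that generates $L'$ and maps into $O$. Assume that for every valuative $M'\subset L'$ containing $P$, the natural map
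\[
O\otimes^{\mathbf L}_{\Z[P]}\Z[M']\longrightarrow O[M']\subset K
\]
is an isomorphism. Then $O$ has an expansion such that each $O_t$ is a localization of $O[M']$, where $M'$ is the preimage of $O_t$ in $L'$ and is valuative.
\end{prop}

\begin{proof}
Consider the pairs $(Q,W)$ as in Lemma \ref{monomial-blowup} with $Q\subset P$. By enlarging $Q$ and multiplying ideals, we see that they form a cofiltered system, and we take their derived pullbacks.

Fix a point $t$ of the limit. For each $(Q,W)$, let $Q'$ be the monoid of characters that are regular at the image of $t$ in $W$. Then $\Spec\Z[Q']$ is an open neighborhood of that image, and the nonunits of $Q'$ vanish there. The union $M'$ of the $Q'$ is valuative, since for $q,q'\in P$ some $W$ principalizes $(q,q')$. Its nonunits map to nonunits of $O_t$, so it is the preimage of $O_t$. Finally, $O_t$ is a localization of
\[
\varinjlim\ O\otimes^{\mathbf L}_{\Z[Q]}\Z[Q']=O\otimes^{\mathbf L}_{\Z[P]}\Z[M']=O[M'].\qedhere
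\]
\end{proof}

\section{Passage to polynomial charts of finite precision}\label{s:charts}

We now introduce the two kinds of rings over which we induct: composite rings and charts. The main point of this section is Proposition \ref{composite}, which replaces a composite ring by charts with a smaller Noetherian part.

\begin{defn}
A \emph{monomial datum} $(L,M,\nu)$ consists of a torsion-free abelian group $L$, a valuative submonoid $M$ such that $L/M^\times$ has finite rational rank, and a nonzero homomorphism $\nu\colon L\to\mathbf R$ with $\nu(M)\geq0$. A \emph{monomial ring} for this datum is a local domain $C$ with a homomorphism $L\to(\Frac C)^\times$ under which $M$ is the preimage of $C$. Elements of $M$, and their images, are called \emph{monomials}.

We let $\fj\subset C$ be the ideal generated by $M\setminus M^\times$. For $a>0$, we let $\fq_a\subset\fj$ be the ideal generated by the monomials $\gamma$ with $\nu(\gamma)\geq a$. An element of $C$ is \emph{primitive} if it is not in $\fj$, and \emph{deep} if every monomial divides it. We say that $C$ \emph{has contents} if $\fj$ is prime and every element that is not deep is a monomial times a primitive element.
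\end{defn}

Any $\gamma\in L$ with $\nu(\gamma)>0$ lies in $M\setminus M^\times$, and every monomial divides one of its powers. The ideals $\fj$ and $\fq_a$ are directed unions of principal ideals generated by monomials. The deep elements form an ideal of $C[M^{-1}]$.

\begin{lemma}\label{contents}
Let $C$ be a monomial ring with contents.
\begin{enumerate}
\item A primitive element is a nonzerodivisor modulo every monomial.
\item Let $\fp\subset C$ be a prime. If $\fp\not\supset\fq_a$, then $C_\fp$ is a localization of $C[M^{-1}]$. If $\fp\supset\fq_a$, then $C_\fp$ is a monomial ring with contents for the same $L$ and $\nu$.
\item Let $O$ be a monomial ring for the same datum as $C$. If $O/\fq_a$ is $\Z[M]$-isomorphic to a local ring of a polynomial ring over $C/\fq_a$, then $O$ has contents.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) Let $f$ be primitive and $fb\in\gamma C$. If $b$ is deep, then $b\in\gamma C$. Otherwise $b=\gamma'b'$ with $b'$ primitive. If $\gamma\nmid\gamma'$, then $fb'\in(\gamma/\gamma')C\subset\fj$, which is impossible.

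(ii) In the first case, a monomial with positive $\nu$ becomes a unit, hence all monomials do. In the second case, $\nu$ is nonnegative on the preimage of $C_\fp$, and the nonunit monomials of $C_\fp$ are the $\gamma\in M$ that lie in $\fp$. For such a $\gamma$ and a primitive $b\in C$, a relation $sb\in\gamma C$ gives $s\in\gamma C\subset\fp$ by (i). Thus $b$ stays primitive in $C_\fp$. It follows that the primitive elements of $C_\fp$ are the unit multiples of those of $C$, which gives the claim.

(iii) The ring $O/\fj$ is a local ring of a polynomial ring over $C/\fj$, hence a domain. Let $x\in O$ not be deep. After finitely many divisions by monomials, we may assume that $x\notin\fq_a$. Modulo $\fq_a$, it is a unit times a polynomial over $C$ whose coefficients are not all in $\fq_a$. Factoring out the monomial common to these coefficients, we get $x\equiv\gamma x'\bmod\fq_a$ with $\nu(\gamma)<a$ and $x'$ primitive. We conclude since $\fq_a\subset\gamma\fj$.
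\end{proof}

\begin{lemma}\label{tor}
Let $C$ have contents and let $f\in C$ be primitive. Put $P=M\times T^{\N}\subset L\times T^{\Z}$ and send $T$ to $f$. For every submonoid $M'\supset P$ of $L\times T^\Z$, the ring $C\otimes^{\mathbf L}_{\Z[P]}\Z[M']$ is discrete and embeds into $\Frac C$.
\end{lemma}

\begin{proof}
It suffices to prove the same for $\Z[J]$, where $J\subset M'$ is a finitely generated $P$-stable subset. After discarding redundant generators, we write them as $\gamma_1T^{i_1},\dots,\gamma_sT^{i_s}$ with $i_1<\dots<i_s$ and $\gamma_{j-1}/\gamma_j\in M$. Adding the generators one at a time filters $\Z[J]$ with graded pieces $\Z[P]$ and $\Z[P]/(\gamma_{j-1}/\gamma_j)$. So $C\otimes^{\mathbf L}_{\Z[P]}\Z[J]$ is an iterated extension of $C$ and the $C/(\gamma_{j-1}/\gamma_j)$. It is thus discrete, and it has no $f$-torsion by Lemma \ref{contents}~(i). After inverting $T$, the module $\Z[J]$ is free on $\gamma_s$, which gives the embedding.
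\end{proof}

\begin{defn}\label{chart}
Let $O$ be a local ring with $R\subset O\subset K$.

We call $O$ \emph{composite} if it comes with a pair $(L,M)$ as above, without $\nu$, and a map $L\to K^\times$ under which $M$ is the preimage of $O$, such that the following holds. The ring $A=O[M^{-1}]$ is Noetherian regular local, its maximal ideal $\fn$ lies in $O$, and every element of $O\setminus\fn$ is a unit times a monomial. Then $O/\fn$ is a valuation ring of $A/\fn$. Regular local rings are composite with $L=1$.

A \emph{chart} on $O$ with $n\geq1$ variables and \emph{precision} $a>0$ consists of a structure of monomial ring on $O$ for which $O[M^{-1}]$ is Noetherian and regular, a countable field $E$, and a monomial ring $B$ with contents for the same datum, with $y\in B$ and $\Frac B=E(y)$. We require:
\begin{enumerate}[label={\upshape(C\arabic*)}]
\item $E^\times\subset L\cdot B^\times$;
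\item the set of products $L\cdot E[y]$ is a ring, and $B$ is a localization of $B\cap(L\cdot E[y])$;
\item we are given a $\Z[M]$-isomorphism $\theta$ from $O/\fq_a$ to the local ring of $(B/\fq_a)[y_2,\dots,y_n]$ at a prime over $\fm_B$.
\end{enumerate}
We attach to a chart the integers
\[
\delta=\dim O[M^{-1}],\qquad n,\qquad\rho=\operatorname{rank}(L/M^\times),\qquad\pi=\dim\bigl((O/\fq_a)/\fm_B\bigr),
\]
where the rank is the rational rank. A composite ring has the invariant $\delta$ and counts as having $n=0$ variables.
\end{defn}

There is no map between $B$ and $O$, and the two rings may have different characteristics. In a chart, $O$ has contents by Lemma \ref{contents}~(iii). A localization of a composite ring at a prime is composite. By Lemma \ref{contents}~(ii), a localization of a chart at a prime is a regular local ring or a chart with the same $n$. In all these cases $\delta$ does not increase.

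\begin{lemma}\label{drop}
Let $O$ be a monomial ring between $R$ and $K$ with $O[M^{-1}]$ Noetherian and regular. Let $B$ be a countable monomial ring for the same datum in which every element is deep or a unit times a monomial. Suppose that $O/\fq_a$ is $\Z[M]$-isomorphic to a local ring of a polynomial ring in $m$ variables over $B/\fq_a$. Then $O$ is composite if $m=0$ and carries a chart with $m$ variables if $m>0$.
\end{lemma}

\begin{proof}
The quotient $V$ of $B$ by its deep elements is a monomial ring and a valuation ring, and $V/\fq_a=B/\fq_a$. If $m>0$, let $y$ be the first variable and take $E=\Frac V$. As the ring of the chart, take the localization of $V[y]$ at the prime determined by $O$. It has contents by Gauss's lemma, and (C1)--(C3) are immediate. If $m=0$, then $O$ has contents by Lemma \ref{contents}~(iii), and $O/\fj$ is a field. So the deep elements of $O$ form the maximal ideal of $O[M^{-1}]$, and $O$ is composite.
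\end{proof}

\begin{prop}\label{composite}
A composite ring $O$ with $\delta>0$ has an expansion in which every $O_t$ is composite or carries a chart, with invariant $\delta$ strictly smaller than that of $O$.
\end{prop}

\begin{proof}
Let $x_1,\dots,x_\delta$ be regular parameters of $A=O[M^{-1}]$, and put $\kappa=A/\fn$ and $V=O/\fn$. Choose monomials $\gamma_1\mid\gamma_2\mid\cdots$ such that every monomial divides one of them. The elements $x_j/\gamma_i$ lie in $\fn\subset O$. Let $T_i$ be the derived pullback of the blow-up of $\bA^\delta$ at the origin along $(x_j/\gamma_i)_j$. By Lemma \ref{monomial-blowup}, $\sF(O)\to\sF(T_i)$ reflects fillings.

The $T_i$ are derived zero loci in $\bP^{\delta-1}_O$ of sections that are multiples of one another, so they form an inverse system. Consider a standard affine open, say the first, and put $\tau=x_1$ and $y=(y_2,\dots,y_\delta)$. There $T_i$ is given by the Koszul complex over $O[y]$ of the elements $(x_j-y_j\tau)/\gamma_i$. The transition map is multiplication by $(\gamma_{i+1}/\gamma_i)^q$ in degree $q$. Hence the colimit is $O[y]$ in degree zero, and in positive degrees it is the Koszul complex over $A[y]$ of the regular sequence $(x_j-y_j\tau)_j$. If $I\subset\fn[y]$ is the ideal of $A[y]$ generated by this sequence, then the colimit is the discrete ring
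\[
O'=O[y]/I\ \subset\ A'=A[y]/I\ \subset\ K.
\]
Thus $(T_i)$ is an expansion. Moreover, $\fn[y]/I=\tau A'$, so $O'/\tau A'=V[y]$ and $O'[1/\tau]=A[1/\tau]$. The last ring is regular of dimension less than $\delta$, which settles the primes of $O'$ not containing $\tau$.

A prime containing $\tau$ contains $\tau A'$, because $(\tau A')^2\subset\tau O'$. At such a prime, use the group $L\times\tau^\Z$ and let $\nu$ be the exponent of $\tau$, so that $\fq_1$ is the extension of $\tau A'$. Regarding $\tau$ as a variable over $\kappa$, form the valuation ring $V'=V+\tau\kappa[\tau]_{(\tau)}$. Each of its nonzero elements is a unit times a monomial, and $V'/\fq_1=V$. We conclude by Lemma \ref{drop}, applied with $a=1$ to the corresponding localization of $V'$.
\end{proof}

\section{Key polynomials and the loss of precision}\label{s:keys}

The goal of this section is Proposition \ref{move}, which turns one more polynomial into a monomial. We treat successor and limit key polynomials together by starting from a sequence of charts, which is allowed to be constant.

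\begin{defn}
A polynomial $f\in E[y]$ is \emph{settled} in $B$ if it is deep or lies in $L\cdot B^\times$.

A chart $\fc'$ \emph{dominates} a chart $\fc$ with the same $E(y)$ and $n$ if:
\begin{enumerate}
\item $O\subset O'$ and $B\subset B'$ are local inclusions, compatible with an inclusion $L\subset L'$, and $\nu'|_L=\nu$;
\item $O'[M'^{-1}]$ is a localization of $O[M^{-1}]$, we have $\rho'=\rho$, and the residue field of $B'$ is algebraic over that of $B$;
\item $a'\leq a$, and the map $O/\fq_a\to O'/\fq_{a'}$ is induced, via $\theta$ and $\theta'$, by $B\to B'$ and $y_j\mapsto y_j$.
\end{enumerate}
\end{defn}

In this situation $\delta'\leq\delta$ and $\pi'=\pi$. Settled polynomials stay settled, since every monomial of $\fc'$ divides one of $\fc$.

\begin{setup}\label{chain}
Let $\fc_0,\fc_1,\dots$ be charts with $n$ variables, each dominating the previous one, such that $a_\infty=\inf a_i>0$. Let $O_\infty$, $B_\infty$, $L_\infty$, $M_\infty$ be the unions. Conditions (C1)--(C3) pass to the union with precision $a_\infty$, and $O_\infty[M_\infty^{-1}]$ is a localization of $O_0[M_0^{-1}]$. However, $B_\infty$ need not have contents.

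Assume that some polynomial is not settled in $B_\infty$, and choose one, $f$, of least degree. This degree is positive by (C1). For each $i$, write
\[
f=\gamma_if_i\qquad\text{with $\gamma_i\in L_i$ and $f_i\in B_i$ primitive.}
\]
Then $f_i$ is a nonunit and $\gamma_{i+1}/\gamma_i\in M_{i+1}$. The numbers $\nu(\gamma_i)$ are bounded, because $f$ is not deep in $B_\infty$. Every $h\in E[y]$ has an expansion
\begin{equation}\label{expansion}
\textstyle h=\sum_jh_jf^j,\qquad\deg h_j<\deg f,
\end{equation}
in which all the $h_j$ are settled in $B_\infty$.
\end{setup}

\begin{lemma}\label{maximal}
The maximal ideal of $B_\infty$ is generated by the nonunit monomials and the $f_i$.
\end{lemma}

\begin{proof}
Let $J$ be the ideal that they generate. We show that each $b\in B_\infty$ is a unit or lies in $J$. By (C2), we may assume that $b\in L_\infty\cdot E[y]$. Expand $b$ as in \eqref{expansion} and discard the deep terms, which lie in $J$. For large $i$, we are left with an element of $B_i$ of the form
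\[
\textstyle b=\sum_{j\in S}m_ju_jf_i^j,\qquad m_j\in L_i,\quad u_j\in B_i^\times,
\]
and we may assume that $S\neq\emptyset$. Let $m$ be one of the $m_j$ that divides all the others. In the local domain $B_i/\fj$, the class of $f_i$ is a nonzero nonunit, so the class of $b/m$ is a unit times a power of it. Thus $b/m$ is primitive. Since $b\in B_i$, this forces $m\in M_i$, and hence all $m_j\in M_i$. Therefore $b$ is congruent modulo $f_i$ to $0$ or to $m_0u_0$, which proves the claim.
\end{proof}

\begin{prop}\label{move}
In Setup \ref{chain}, let $0<a'<a_\infty$. There is an expansion of $O_\infty$ such that each $O_t$ at a closed point $t$ is of one of the following types:
\begin{enumerate}[label={\upshape(\alph*)}]
\item it is composite or carries a chart, with $n-1$ variables and with $\delta$ at most that of $\fc_0$;
\item it carries a chart $\fc'$ of precision $a'$ that dominates every $\fc_i$, in which $f$ is settled and $B'/\fj$ is a discrete valuation ring.
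\end{enumerate}
\end{prop}

\begin{proof}
\emph{Step 1: transferring the key polynomial.} Choose $N$ such that the monomials $c_i=\gamma_i/\gamma_N$ satisfy $\nu(c_i)\leq a_\infty-a'$ for all $i\geq N$. Choose $g\in O_N$ whose class corresponds to $f_N$ under $\theta_N$. For $i\geq N$, the class of $g$ in $O_i/\fq_{a_i}$ corresponds to $c_if_i$, and $\fq_{a_i}\subset c_i\fq_{a'}$. Therefore
\[
g_i=g/c_i\in O_i,\qquad\text{and $g_i$ corresponds to $f_i$ modulo $\fq_{a'}$.}
\]
In particular, $g_i$ is a primitive nonunit of $O_i$. This step is the only one in which precision is lost.

\emph{Step 2: the expansion.} Put $L'=L_\infty\times T^\Z$, and send $T$ to $g$ in $K$ and to $f_N$ in $E(y)$. The monoids $P_i=M_i\times(T/c_i)^{\N}$ increase with $i$, and their union $P$ is ind-free by Lemma \ref{goward}. Let $M'\supset P$ be valuative in $L'$. Apply Lemma \ref{tor} to $(O_i,g_i)$ and to $(B_i,f_i)$, with the monoid $M'\cap(L_i\times T^\Z)$, and pass to the colimit. This gives
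\begin{equation}\label{tensor}
O_\infty\otimes^{\mathbf L}_{\Z[P]}\Z[M']=O_\infty[M'],\qquad B_\infty\otimes^{\mathbf L}_{\Z[P]}\Z[M']=B_\infty[M'].
\end{equation}
So Proposition \ref{toric} provides an expansion of $O_\infty$.

Fix a closed point $t$, put $O'=O_t$, and let $M'$ be the corresponding monoid. As $O'$ dominates $O_\infty$, we have $M'\cap L_\infty=M_\infty$, and the nonunits of $P$ are nonunits of $M'$. By Step 1, the identification of $O_\infty/\fq_{a'}$ with a local ring of $(B_\infty/\fq_{a'})[y_2,\dots,y_n]$ is $\Z[P]$-linear. We tensor it with $\Z[M']$ and use \eqref{tensor}. We obtain a local ring $B'$ of $B_\infty[M']$ dominating $B_\infty$ such that
\begin{equation}\label{theta}
\text{$O'/\fq_{a'}O'$ is the local ring of $(B'/\fq_{a'}B')[y_2,\dots,y_n]$ at a prime over $\fm_{B'}$.}
\end{equation}
In particular, $M'$ is also the preimage of $B'$ in $L'$.

\emph{Step 3: the case when every element of $M_\infty$ divides $T$ in $M'$.} Here $M'=M_\infty\cup L_\infty T^{>0}$. We keep the monomial datum $(L_\infty,M_\infty,\nu)$, for which $f$ is deep in $B'$. By \eqref{expansion}, every polynomial is settled in $B'$. By (C2), $B'$ is a localization of a subring of $L_\infty\cdot E[y]$, so each of its elements is deep or a unit times a monomial. The ring $O'[M_\infty^{-1}]$ is a localization of $O_\infty[M_\infty^{-1}]$. Lemma \ref{drop} and \eqref{theta} show that $O'$ is of type (a).

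\emph{Step 4: the remaining case.} Now $T$ divides an element of $M_\infty$, and hence so does every element of $M'$. Thus $O'[M'^{-1}]$ is a localization of $O_\infty[M_\infty^{-1}]$. The powers of any $\gamma\in M_\infty$ with $\nu(\gamma)>0$ are cofinal in the ordered group $L'/M'^\times$. So $\nu$ extends uniquely to a homomorphism $\nu'\colon L'\to\mathbf R$ that is nonnegative on $M'$. We use the datum $(L',M',\nu')$. Conditions (C1) and (C2) are inherited, with $L'\cdot E[y]=(L_\infty\cdot E[y])[1/f]$, and (C3) follows from \eqref{theta} by passing to a quotient.

It remains to see that $B'$ has contents. Let $\kappa$ be the residue field of $B_\infty$. By \eqref{tensor} and Lemma \ref{maximal},
\[
B_\infty[M']/(M'\setminus M'^\times)=\kappa\otimes_{\Z[M_\infty^\times]}\Z[M'^\times].
\]
The group $M'^\times/M_\infty^\times$ embeds into $L'/L_\infty=\Z$. So this ring is $\kappa$ or a Laurent polynomial ring $\kappa[z^{\pm1}]$, graded by the exponent of $T$. In particular, $\fj$ is prime in $B'$. By \eqref{expansion}, a polynomial is the sum of a deep element and of terms $m_ju_j$, where $u_j\in B_\infty^\times$ and the $m_j\in L'$ have distinct exponents of $T$. If there is at least one such term, divide by an $m_j$ that divides the others. The result is nonzero in the displayed ring, because its surviving terms have distinct degrees. By (C2), it follows that $B'$ has contents.

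If $B'/\fj$ is a field, then $O'$ is of type (a) by Lemma \ref{drop}. Otherwise, $B'/\fj$ is the local ring of $\kappa[z^{\pm1}]$ at a closed point. Then the residue field of $B'$ is algebraic over $\kappa$, and $\rho$ is unchanged since $M'^\times\neq M_\infty^\times$. The polynomial $f$ is the image of $\gamma_NT$, so it is settled. Hence $O'$ is of type (b).
\end{proof}

\section{Proof of the main theorem}\label{s:proof}

We now combine Propositions \ref{composite} and \ref{move}. The remaining difficulty is that the precision must stay positive through infinitely many steps.

\begin{thm}\label{birational}
In Setup \ref{setup}, every composite ring and every ring carrying a chart is good. In particular, $\sF(R)$ is contractible.
\end{thm}

\begin{proof}
We induct lexicographically on $(\delta,n,\rho,\pi)$, where only $\delta$ matters when $n=0$. A composite ring with $\delta=0$ is a valuation ring of $K$, hence good. A composite ring with $\delta>0$ is good by Proposition \ref{composite}, Lemma \ref{localize}, and the induction hypothesis.

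Now let $\fc_0$ be a chart with $n\geq1$ variables, and suppose that some $\sigma\colon\partial\Delta^k\to\sF(O_0)$ cannot be filled. Call a chart dominating $\fc_0$ \emph{obstructed} if $\sigma$ cannot be filled over it.

\smallskip
\emph{Claim. Let $\fc_0,\fc_1,\dots$ be obstructed charts, each dominating the previous one, with $a_\infty=\inf a_i>0$. Then there is a polynomial $f$, not settled in $B_\infty$, with the following property. For every $a'\in(0,a_\infty)$, there is an obstructed chart of precision $a'$ that dominates all the $\fc_i$ and in which $f$ is settled.}
\smallskip

Since $\sF$ is finitary, $\sigma$ cannot be filled over $O_\infty$. If all polynomials were settled in $B_\infty$, then (C2) and Lemma \ref{drop} would present $O_\infty$ with $n-1$ variables, and it would be good. So we are in Setup \ref{chain}, and we take the $f$ chosen there. Given $a'$, consider the expansion of Proposition \ref{move}.

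We check that its nonclosed points are good. Their rings are localizations $O'_\fp$, at nonmaximal primes, of the rings $O'$ at closed points. If $O'$ is of type (a), then all its localizations are good by induction. If it is of type (b), there are four possibilities.
\begin{itemize}
\item If $\fp\not\supset\fq_{a'}$, then $O'_\fp$ is regular local of dimension at most $\delta$, so it is composite.
\item If $\fp\supset\fq_{a'}$ and $\fp\not\supset\fj$, then $O'_\fp$ carries a chart with $n$ variables and smaller $\rho$.
\item If $\fp\supset\fj$ lies over the generic point of $B'/\fj$, then Lemma \ref{drop} lowers $n$.
\item If $\fp\supset\fj$ lies over the closed point of $B'/\fj$, then $n$ and $\rho$ are unchanged and $\pi$ is smaller.
\end{itemize}
In each case the induction hypothesis applies. By Lemma \ref{localize}, there is a closed point at which $\sigma$ cannot be filled. It is not of type (a), so it is of type (b). This proves the claim.

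Enumerate the countable set $E[y]$ as $p_0,p_1,\dots$. We construct obstructed charts $\fc_i$ and real numbers $b_i$ with $0<b_i<a_i$, starting from $b_0=a_0/2$. Suppose that $\fc_i$ and $b_i$ are given. If there is an obstructed chart of precision greater than $b_i$ that dominates $\fc_i$ and in which $p_i$ is settled, let $\fc_{i+1}$ be such a chart. Otherwise put $\fc_{i+1}=\fc_i$. In both cases, choose $b_{i+1}$ with
\[
b_i<b_{i+1}<a_{i+1}.
\]
The $a_i$ do not increase and the $b_i$ increase strictly, so $a_\infty>b_i$ for every $i$.

Apply the claim to this sequence, write its polynomial as $f=p_j$, and only then choose $a'\in(b_j,a_\infty)$. The chart provided by the claim shows that the first alternative held at step $j$. So $p_j$ is settled in $B_{j+1}$, and hence in $B_\infty$. This is a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
By Lemma \ref{spectral}, it suffices to treat the local rings of $X$. By Lemma \ref{countable}, each is a filtered union of countable regular local $\Lambda$-subalgebras. Since $\sF$ is finitary, we conclude by Theorem \ref{birational}.
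\end{proof}

\begin{proof}[Proof of Theorem \ref{geom}]
(i)$\Rightarrow$(ii). Pencil covers and their maps to $\wt X$ involve finitely presented data, so they descend along limits. We may therefore assume that $X$ is local. By Lemma \ref{countable}, $\wt X$ then descends to a proper scheme $Y$ with generic fiber $\Spec K$ over a ring $R$ as in Setup \ref{setup}.

For a model $T$, let $\sF(T)$ be a point if the classical truncation of $T$ has a pencil cover whose members admit $R$-morphisms to $Y$, and let it be empty otherwise. This is a finitary Zariski sheaf. It sends pencils to equivalences, because the truncation of a derived pencil is a classical pencil. It is a point on valuation rings of $K$ containing $R$, by the valuative criterion. By Theorem \ref{birational}, $\sF(R)$ is a point.

(ii)$\Rightarrow$(iii). A chain ring is local, and one of any two of its elements divides the other. So $C$-points lift through open covers and through pencils.

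(iii)$\Rightarrow$(i). Let $(A,\fm,k)$ be the local ring at a point $x$ with $\fm\neq0$, and let $\wt X$ be the blow-up of the reduced closure of $x$. Let $k'/k$ be a field extension and let $\lambda\colon\fm/\fm^2\otimes_kk'\to k'$ be a nonzero linear form. Choose a flat local extension $A\to A'$ with maximal ideal $\fm A'$ and residue field $k'$ \cite[$0_{\mathrm{III}}$, 10.3.1]{EGA}. The quotient $C$ of $A'/\fm^2A'$ by $\ker\lambda$ is a chain ring of length two.

A lift of this $C$-point to $\wt X$ sends the closed point to $[\lambda]$. Indeed, on an affine open of the blow-up where $\fm$ is generated by $x_1$, the relations $x_j=y_jx_1$ give $\lambda(x_j)=\bar y_j\lambda(x_1)$. So the fiber $\operatorname{Proj}(\operatorname{gr}_\fm A)$ contains every point of the projectivized tangent space. Comparing dimensions gives $\dim A=\dim_k\fm/\fm^2$.
\end{proof}

\section{Riemann--Zariski spaces and the gluing of torsors}\label{s:appl}

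We apply the preceding results to the fibers of a map of sheaves, first for modifications and then for torsors.

\begin{cor}\label{RZ}
Let $\sF$ be a finitary Zariski sheaf of spaces on derived schemes that sends pencils to equivalences. For a regular Noetherian integral scheme $X$ of finite dimension, the map $\sF(X)\to\varinjlim_{\wt X}\sF(\wt X)$ to the colimit over all modifications is an equivalence.
\end{cor}

\begin{proof}
Let $K$ be the function field. For a finite set $\Phi\subset K$, let $X_\Phi$ be the reduced closure of the corresponding $K$-point in $X\times(\bP^1)^\Phi$. By Chow's lemma, the $X_\Phi$ are cofinal among modifications. By Lemmas \ref{spectral} and \ref{countable}, we may assume that $X=\Spec R$ with $R$ local and countable.

For a model $T$, define the classical scheme $T_\Phi$ in the same way, letting it be empty if the generic fiber of $T$ is empty. The functor $T\mapsto T_\Phi$ preserves Zariski covers, intersections of opens, and cofiltered limits with affine transition maps. So $\sF^\sharp(T)=\varinjlim_\Phi\sF(T_\Phi)$ is a finitary Zariski sheaf that receives a map from $\sF$. This map is an equivalence on valuation rings of $K$.

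For a pencil $T'\to T$ between models, $T'_\Phi\to T_\Phi$ is an isomorphism once $\Phi$ contains the ratios of the two sections on a finite trivializing cover. Hence $\sF^\sharp$ also sends pencils to equivalences. The fiber of $\sF\to\sF^\sharp$ over any point of $\sF^\sharp(R)$ therefore satisfies Setup \ref{setup}, and Theorem \ref{birational} applies.
\end{proof}

For instance, a pencil $q\colon T'\to T$ satisfies $Rq_*\sO_{T'}=\sO_T$, since $\sO(-1)$ has no cohomology on $\bP^1$. So Corollary \ref{RZ} applies to coherent cohomology.

Recall that the rh-topology is generated by Zariski covers and finitely presented abstract blow-ups. Every rh-cover of a valuation ring has a section, and valuation rings detect isomorphisms of finitary rh-sheaves of sets \cite{GL01,GK15}. For a smooth affine group scheme $G$, let $\mathbf BG$ be the stack of \'etale $G$-torsors and let $\mathbf BG^{\rh}$ be its rh-sheafification. The latter is finitary and agrees with $\mathbf BG$ on valuation rings. We extend it to derived schemes by classical truncation.

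The next lemma is a derived form of a descent criterion of Ishimura \cite{Ish83}.

\begin{lemma}\label{descent}
Let $G\subset\GL_r$ be a smooth closed subgroup with affine quotient over a Noetherian ring, and let $q\colon T'\to T$ be a pencil over that ring.
\begin{enumerate}
\item The functor $\mathbf BG(T)\to\mathbf BG(T')$ is fully faithful. Its image consists of the torsors that are constant on each classical fiber of $q$.
\item The functor $\mathbf BG^{\rh}(T)\to\mathbf BG^{\rh}(T')$ is fully faithful.
\item For a field $k$, the functor $\mathbf BG(\bP^1_k)\to\mathbf BG^{\rh}(\bP^1_k)$ is fully faithful.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) Since $Rq_*\sO_{T'}=\sO_T$, an affine derived $T$-scheme has the same sections over $T$ and over $T'$. This gives full faithfulness. It also reduces the second assertion to vector bundles, since $\GL_r/G$ is affine.

We may assume that $T$ is local with residue field $k$ and that $q$ is not an isomorphism. The derived closed fiber is then $\bP^1_k$ with structure sheaf $\sO\oplus\sO(-1)[1]$. If a vector bundle $\sE$ of rank $r$ is trivial on $\bP^1_k$, then the perfect complex $Rq_*\sE$ has fiber $k^r$ in degree zero, so it is free. The map $q^*Rq_*\sE\to\sE$ is an isomorphism on the closed fiber, hence everywhere by properness.

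(iii) The local rings of $\bP^1_k$ are valuation rings. So rh-sheafification does not change the Zariski sheaf of isomorphisms between two torsors.

(ii) We must compare two finitary rh-sheaves of isomorphisms on $T$-schemes. By a limit argument, all the data are defined over a Noetherian scheme, so we may test after base change to a valuation ring $V$. The two objects are then ordinary torsors, and their sheaf of isomorphisms is the rh-sheafification of an affine $V$-scheme $Y$.

A section of this sheaf over $T'$ is determined by its values on valuation rings, hence by its values on fields. On each fiber $\bP^1_k$ it is a morphism to $Y$ by (iii), so it is constant. Since $q$ has a section over $V$, every section over $T'$ is the pullback of a unique section over $V$.
\end{proof}

\begin{thm}\label{torsors}
For a reductive group scheme $G$ over a regular Noetherian scheme $X$, the functor $\mathbf BG(X)\to\mathbf BG^{\rh}(X)$ is an equivalence.
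\end{thm}

\begin{proof}
Both sides are finitary Zariski stacks. By Lemma \ref{countable}, we may assume that $X=\Spec R$ with $R$ countable and local. Then $G$ embeds into some $\GL_r$ \cite[3.2]{Tho87}, and the quotient is affine \cite[9.4.1, 9.7.5]{Alp14}.

Fix $\xi\in\mathbf BG^{\rh}(R)$ and let $\sF$ be the fiber of $\mathbf BG\to\mathbf BG^{\rh}$ over $\xi$. It is a finitary Zariski sheaf on derived $R$-schemes that is contractible on valuation rings. Let $T'\to T$ be a pencil. By Lemma \ref{descent}~(iii), a torsor over $T'$ that is rh-isomorphic to $\xi$ is constant on the fibers. By parts (i) and (ii), both the torsor and the isomorphism descend uniquely to $T$. So $\sF(T)\to\sF(T')$ is an equivalence, and $\sF(R)$ is contractible by Theorem \ref{main}.
\end{proof}

Guo's theorem \cite{Guo24} states that a torsor under a reductive group scheme over a valuation ring is trivial if it is trivial over the fraction field. It identifies the torsors that are rh-locally trivial.

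\begin{cor}\label{GS}
For a reductive group scheme $G$ over a regular Noetherian integral scheme $X$ with function field $K$,
\[
H^1_{\rh}(X,G)\cong\ker\bigl(H^1_{\et}(X,G)\to H^1_{\et}(K,G)\bigr).
\]
\end{cor}

\begin{proof}
By Theorem \ref{torsors}, the left side classifies the $G$-torsors over $X$ that are trivial over every valuation ring mapping to $X$. These are generically trivial. Conversely, consider a generically trivial torsor. For each $x\in X$, a regular system of parameters gives a valuation ring of $K$ that dominates $\sO_{X,x}$ and has the same residue field. By Guo's theorem, the torsor is trivial over it, hence at $x$. So the torsor is trivial over the fraction field of every valuation ring mapping to $X$, and a second application of Guo's theorem finishes the proof.
\end{proof}

\appendix
\section{Spectral spaces, monoids, and countable subrings}\label{app}

We record the standard facts used above.

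\begin{lemma}\label{spectral}
A ring between a Noetherian domain $R$ and its fraction field has dimension at most $\dim R$. On a spectral space of finite dimension, a map of sheaves of spaces that is an equivalence on stalks is an equivalence. In particular, if a sheaf $\sS$ on such a space has contractible stalks along a cofiltered intersection $W$ of quasi-compact opens $U$, then $\varinjlim_U\sS(U)$ is contractible.
\end{lemma}

\begin{proof}
The first assertion is the equality of the Krull and valuative dimensions of a Noetherian domain. The second follows from \cite[3.12]{CM21}, which bounds the homotopy dimension of a spectral space by its Krull dimension. For the third, the colimit is the space of sections of the restriction of $\sS$ to the spectral space $W$.
\end{proof}

\begin{lemma}\label{goward}
For $Q\cong\N^i\times\Z^j$, each nonzero monomial ideal of $\Z[Q]$ becomes invertible after a sequence of blow-ups of intersections of two toric prime divisors. A valuative submonoid $M$ of a torsion-free abelian group is ind-free.
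\end{lemma}

\begin{proof}
The first assertion is Goward's algorithm \cite{Gow05}, which only involves exponents and so works over $\Z$. The second goes back to Zariski's use of Perron transformations and follows from the first.

Indeed, a finite set $S\subset M$ generates a lattice, which has a basis contained in $M$. Let $Q$ be the monoid generated by this basis. Choose a sequence of blow-ups as above after which, on each affine toric open, every element of $S$ or its inverse is regular. Since $M$ is valuative, the monoid of some affine toric open lies in $M$. Inverting those of its elements that are units of $M$ gives a monoid of the form $\N^i\times\Z^j$ that contains $S$.
\end{proof}

\begin{lemma}\label{countable}
Every countable subset of a regular local ring $R$ lies in a countable regular local subring dominated by $R$.
\end{lemma}

\begin{proof}
By the L\"owenheim--Skolem theorem, there is a countable elementary subring $R_0$ containing the subset and a regular system of parameters. Then $R_0$ is local, and these parameters form a regular sequence generating its maximal ideal. Each finitely generated ideal $I\subset R_0$ satisfies $IR\cap R_0=I$. Hence $R_0$ is Noetherian, and therefore regular.
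\end{proof}

\begin{thebibliography}{Pop26b}
\bibitem[Alp14]{Alp14} J. Alper, \emph{Adequate moduli spaces and geometrically reductive group schemes}, Algebr. Geom. \textbf{1} (2014).
\bibitem[CM21]{CM21} D. Clausen and A. Mathew, \emph{Hyperdescent and \'etale $K$-theory}, Invent. Math. \textbf{225} (2021).
\bibitem[CP08]{CP08} V. Cossart and O. Piltant, \emph{Resolution of singularities of threefolds in positive characteristic. I}, J. Algebra \textbf{320} (2008).
\bibitem[Del84]{Del84} P. Deligne, \emph{Les corps locaux de caract\'eristique $p$, limites de corps locaux de caract\'eristique $0$}, in: Repr\'esentations des groupes r\'eductifs sur un corps local, Hermann, 1984.
\bibitem[EGA]{EGA} A. Grothendieck and J. Dieudonn\'e, \emph{\'El\'ements de g\'eom\'etrie alg\'ebrique. III, premi\`ere partie}, Publ. Math. IH\'ES \textbf{11} (1961).
\bibitem[GK15]{GK15} O. Gabber and S. Kelly, \emph{Points in algebraic geometry}, J. Pure Appl. Algebra \textbf{219} (2015).
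\bibitem[GL01]{GL01} T. Goodwillie and S. Lichtenbaum, \emph{A cohomological bound for the $h$-topology}, Amer. J. Math. \textbf{123} (2001).
\bibitem[Gow05]{Gow05} R. Goward, \emph{A simple algorithm for principalization of monomial ideals}, Trans. Amer. Math. Soc. \textbf{357} (2005).
\bibitem[GR03]{GR03} O. Gabber and L. Ramero, \emph{Almost ring theory}, Lecture Notes in Math. \textbf{1800}, Springer, 2003.
\bibitem[Guo24]{Guo24} N. Guo, \emph{The Grothendieck--Serre conjecture over valuation rings}, Compos. Math. \textbf{160} (2024); arXiv:2008.02767.
\bibitem[Guo26]{Guo26} N. Guo, \emph{Grothendieck--Serre for quasi-split groups over two-dimensional regular local rings}, arXiv:2611.29864.
\bibitem[Hir64]{Hir64} H. Hironaka, \emph{Resolution of singularities of an algebraic variety over a field of characteristic zero}, Ann. of Math. \textbf{79} (1964).
\bibitem[Ish83]{Ish83} S. Ishimura, \emph{A descent problem of vector bundles and its applications}, J. Math. Kyoto Univ. \textbf{23} (1983).
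\bibitem[IT14]{IT14} L. Illusie and M. Temkin, \emph{Gabber's modification theorem (log smooth case)}, Ast\'erisque \textbf{363--364} (2014), Expos\'e X.
\bibitem[Kap42]{Kap42} I. Kaplansky, \emph{Maximal fields with valuations}, Duke Math. J. \textbf{9} (1942).
\bibitem[Kha20]{Kha20} A. Khan, \emph{Algebraic $K$-theory of quasi-smooth blow-ups and cdh descent}, Ann. H. Lebesgue \textbf{3} (2020).
\bibitem[KR]{KR} A. Khan and D. Rydh, \emph{Virtual Cartier divisors and blow-ups}, arXiv:1802.05702.
\bibitem[KST18]{KST18} M. Kerz, F. Strunk, and G. Tamme, \emph{Algebraic $K$-theory and descent for blow-ups}, Invent. Math. \textbf{211} (2018).
\bibitem[Liu26]{Liu26} F. Liu, \emph{The unramified Grothendieck--Serre conjecture}, arXiv:2609.20015.
\bibitem[Mac36]{Mac36} S. MacLane, \emph{A construction for absolute values in polynomial rings}, Trans. Amer. Math. Soc. \textbf{40} (1936).
\bibitem[Pop26a]{Pop26a} D. Popescu, \emph{Valuation rings as limits of complete intersection rings}, Math. Nachr. \textbf{299} (2026); arXiv:2004.11004.
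\bibitem[Pop26b]{Pop26b} D. Popescu, \emph{Extension of valuation rings as limits of complete intersection algebras}, arXiv:2609.00767.
\bibitem[Tho87]{Tho87} R. Thomason, \emph{Equivariant resolution, linearization, and Hilbert's fourteenth problem over arbitrary base schemes}, Adv. Math. \textbf{65} (1987).
\bibitem[Tur26]{Tur26} A. Tursunbaev, \emph{The Colliot-Th\'el\`ene conjecture on the isotropy of quadratic forms}, arXiv:2612.04284.
\bibitem[Vaq07]{Vaq07} M. Vaqui\'e, \emph{Extension d'une valuation}, Trans. Amer. Math. Soc. \textbf{359} (2007).
\bibitem[Zar40]{Zar40} O. Zariski, \emph{Local uniformization on algebraic varieties}, Ann. of Math. \textbf{41} (1940).
\end{thebibliography}

\end{document}
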